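\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{eproof}{\noindent{\it\textbf{Proof}}\\ $\lhd$~}{~$\rhd$\medskip}

\begin{document}

\title{Sharp dimensional isoperimetric and Brunn-Minkowski inequalities for the Cauchy, Barenblatt and Gaussian measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We solve the isoperimetric problem, in every dimension and for every volume, for all generalized Cauchy (or Student) measures $(1+|x|^2)^{-\beta}dx$ and all Barenblatt measures $(1-|x|^2)_+^{\beta}dx$. The minimum is attained by balls, which need not be centered, by their complements or by half-spaces. The main tool is a sharp remainder term in the isoperimetric form of the Borell-Brascamp-Lieb inequality, which also applies to uniformly log-concave measures. We then find the least Gaussian measure of a Minkowski combination of sets of given measures, for all the coefficients which the Ehrhard-Borell inequality leaves out. Non-centered balls are again extremal.
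\end{abstract}

\section*{Introduction}

This paper is about sets of given measure whose boundary, or whose Minkowski sum, is as small as possible. Three classical statements form its background.

\begin{itemize}
\item Let $\mu$ be a measure on $\R^n$ with a continuous density $f$. The perimeter of a Borel set $A$ is
$$
\Per_\mu(A)=\int_{\partial^*A}f\,d\mathcal H^{n-1},
$$
where $\partial^*A$ is the reduced boundary; it is $+\infty$ if $A$ does not have locally finite perimeter in $\{f>0\}$. It is the same for $A$ and its complement, and does not exceed the outer Minkowski content. A set is \emph{isoperimetric} if it has the least perimeter among the sets of its measure. For the standard Gaussian measure $\gamma$, half-spaces are isoperimetric~\cite{ST,Bo75}.

\item Let $\Phi$ be the standard normal distribution function and $\alpha_1,\dots,\alpha_k>0$. The Ehrhard-Borell inequality~\cite{Eh,Bo03}
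\begin{equation}\label{EB}
\Phi^{-1}\Big(\gamma\Big(\sum_i\alpha_iA_i\Big)\Big)\ge\sum_i\alpha_i\,\Phi^{-1}(\gamma(A_i))
\end{equation}
says that parallel half-spaces have the smallest Minkowski combination. C.~Borell~\cite{Bo08} (see also~\cite{BaHu}) proved that it holds for all Borel sets if and only if
\begin{equation}\label{range}
\sum_i\alpha_i\ge1\qquad\text{and}\qquad\alpha_j-\sum_{i\ne j}\alpha_i\le1\quad\text{for all }j.
\end{equation}

\item Let $d\mu=W^{-n}dx$ with $W$ positive and convex. By the Borell-Brascamp-Lieb inequality~\cite{Bo75b}, $\mu(\lambda A+(1-\lambda)B)\ge\mu(B)$ for $\lambda\in[0,1]$ whenever $\mu(A)=\mu(B)$. If $B$ is the ball with center $x_0$ and radius $r$, differentiation at $\lambda=1$ gives
\begin{equation}\label{mink}
\int_{\partial^*A}\big(r-(x-x_0)\cdot\mathbf n\big)\,W^{-n}\,d\mathcal H^{n-1}\ge0,
\end{equation}
where $\mathbf n$ is the outer normal (see~\cite{MR} for inequalities of this type).
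\end{itemize}

The dimension appears in the third statement only. F.~Bolley, I.~Gentil and A.~Guillin~\cite{BGG} used the Borell-Brascamp-Lieb inequality and optimal transport to bring it into the logarithmic Sobolev, Talagrand and Brascamp-Lieb inequalities. One of their motivations was C.~Villani's question~\cite[p.~605]{Vi} of how finite dimension should sharpen concentration. We pursue this aim for sets, where it leads to two extremal problems.

\medskip

The first one concerns the generalized Cauchy and the Barenblatt probability measures
$$
d\mu_\beta=\frac{1}{Z_\beta}\,(1+|x|^2)^{-\beta}dx\quad(\beta>n/2),\qquad\quad d\eta_\beta=\frac1{Z'_\beta}\,(1-|x|^2)_+^{\beta}\,dx\quad(\beta>0).
$$
They play the role of $\gamma$ among the measures $W^{-n}dx$, and tend to $\gamma$ after scaling as $\beta\to\infty$. To our knowledge their isoperimetric sets were known only for $n=1$~\cite{BH}. In higher dimension, bounds on the Cauchy isoperimetric profile and related functional inequalities are due to S.~Bobkov~\cite{Bob}, S.~Bobkov and M.~Ledoux~\cite{BL}, and P.~Cattiaux, N.~Gozlan, A.~Guillin and C.~Roberto~\cite{CGGR}; see also~\cite{Mi}. Ehrhard-type inequalities for Cauchy measures have recently been proved for convex sets~\cite{HTW,BMZ}. The closest exact solutions are those for the uniform measure on a ball~\cite{BS}, for radial log-convex densities~\cite{Ch}, and for the densities $|x|^p$~\cite{BBCLT}.

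The second problem is to minimise $\gamma(\sum\alpha_iA_i)$, given the $\gamma(A_i)$, when~\eqref{range} fails. Half-spaces are then no longer extremal, and the answer turns out to depend on $n$. Other Gaussian Brunn-Minkowski inequalities, with a dimensional exponent or with several covariances, can be found in~\cite{EM,MNT,Am}. We are not aware of an earlier determination of this minimum.

\bigskip
\noindent{\bf Plan of the paper and main results}
\smallskip

In Section~\ref{sec1} (Theorem~\ref{thm-gen}) we add a sharp remainder term to~\eqref{mink}. If $W(x)=\W(x,|x|^2)$ for a convex function $\W(x,z)$, then the left-hand side of~\eqref{mink} is at least
$$
n\int_{A\triangle B}\frac{\partial_z\W}{\W}\;\big||x-x_0|^2-r^2\big|\,d\mu .
$$
This covers all the measures $e^{-V}dx$ with $\mathrm{Hess}(V)\ge R\,\mathrm{Id}_n$.

In Section~\ref{sec2} (Theorem~\ref{thm-iso}) we solve the first problem. Up to complements, and to half-spaces at volume $1/2$, the following balls are isoperimetric and account for all volumes:
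$$
\begin{array}{ll}
\text{for }\mu_\beta,\ n/2<\beta\le n: & \text{the centered balls of measure at least }1/2;\\[1mm]
\text{for }\mu_\beta,\ \beta\ge n: & B\big(x_0,\sqrt{|x_0|^2+1}\,\big)\text{ for }x_0\in\R^n,\text{ and }B(0,r)\text{ for }r\ge1;\\[1mm]
\text{for }\eta_\beta,\ \beta>0: & B\big(x_0,\sqrt{|x_0|^2-1}\,\big)\text{ for }|x_0|>1.
\end{array}
$$
We also obtain exact concentration inequalities (Corollary~\ref{coro-conc}).

In Section~\ref{sec3}, which can be read independently, we solve the second problem. If $\sum\alpha_i<1$, then
$$
\gamma\Big(\sum_i\alpha_iA_i\Big)\ge\gamma\Big(\sum_i\alpha_iB_i\Big)
$$
for explicit balls $B_i$ with $\gamma(B_i)=\gamma(A_i)$, and these are the only extremal sets up to rotations and null sets (Theorem~\ref{thm-ehr}). The remaining coefficients are treated in Corollary~\ref{coro-all}. Two calculus lemmas are proved in the appendices.

\medskip
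\noindent{\it Notation}: $B(x_0,r)$ is the closed Euclidean ball and $A^s$ is the closed $s$-neighbourhood of $A$. Sums of Borel sets are analytic, hence measurable.

\section{A dimensional isoperimetric inequality}\label{sec1}

\subsection{A remainder term in the Borell-Brascamp-Lieb inequality}

\begin{thm}[Dimensional isoperimetric inequality]\label{thm-gen}
Let $\W:\R^n\times\R\to(0,\infty)$ be convex and $\mathcal C^1$. Let $B=B(x_0,r)$ and $Q(x)=|x-x_0|^2-r^2$. For $t\ge0$ set
$$
d\mu_t=\W\big(x,\,|x|^2+(e^t-1)Q(x)\big)^{-n}dx,\qquad\mu=\mu_0 .
$$
If $A$ is compact and $\mu(A)\ge\mu(B)$, then
\begin{equation}\label{flow}
\mu_t\big(e^{-t}A+(1-e^{-t})B\big)\ge\mu_t(B),\qquad t\ge0.
\end{equation}
If $A$ is a bounded set of finite perimeter and $\mu(A)=\mu(B)$, then
\begin{equation}\label{deficit}
\int_{\partial^*A}\big(r-(x-x_0)\cdot\mathbf n\big)\,\W^{-n}\,d\mathcal H^{n-1}\ge n\int_{A\triangle B}\frac{\partial_z\W}{\W}\,|Q|\,d\mu,
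\end{equation}
where $\W$ and $\partial_z\W$ are evaluated at $(x,|x|^2)$.
\end{thm}

If $\W$ does not depend on $z$, this is~\eqref{mink}. The choice $\W=\exp\big[\frac1n\big(V(x)-\frac R2|x|^2+\frac R2z\big)\big]$ and the divergence theorem give a statement for the measures studied in~\cite{BGG}.

\begin{coro}[Uniformly log-concave measures]
Let $d\mu=e^{-V}dx$, where $V$ is $\mathcal C^2$ and $\mathrm{Hess}(V)\ge R\,\mathrm{Id}_n$. If $A$ is bounded and has the same measure as $B=B(x_0,r)$, then
$$
r\,\Per_\mu(A)\ge\int_A\big(n-(x-x_0)\cdot\nabla V\big)\,d\mu+\frac R2\int_{A\triangle B}\big||x-x_0|^2-r^2\big|\,d\mu .
$$
\end{coro}

The Bakry-Ledoux theorem~\cite{BaLe} compares such a measure with a Gaussian one. The bound above is of another kind: for every $V$ it is an equality when $A=B$.

For radial measures we use the identity $2x\cdot(x-x_0)-Q(x)=|x|^2+r^2-|x_0|^2$. Since $(1_A-1_B)Q=1_{A\triangle B}|Q|$, the divergence theorem turns~\eqref{deficit} into the following form.

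\begin{coro}[Radial measures]
Let $d\mu=f(|x|^2)dx$, where $f>0$ and $f^{-1/n}$ is convex and $\mathcal C^1$ on $\R$. If $A$ is bounded and has the same measure as $B=B(x_0,r)$, then
\begin{equation}\label{radial}
r\,\big(\Per_\mu(A)-\Per_\mu(B)\big)\ge\int(1_A-1_B)\,\big(|x|^2+r^2-|x_0|^2\big)\,f'(|x|^2)\,dx .
\end{equation}
\end{coro}

Both sides of~\eqref{radial} vanish when $A$ is the image of $B$ by an orthogonal map. Hence~\eqref{deficit} has equality cases with a nonzero remainder, and the constants $n$ and $R/2$ in front of the remainders are optimal.

\subsection{A one-dimensional inequality}

The following lemma is the core of the proof. We match the two parts of a symmetric difference by the \emph{decreasing} rearrangement, and find that the resulting bound is an exact derivative.

\begin{lemma}\label{lem-1d}
Let $p<q$, $Q(x)=(x-p)(x-q)$, and let $I$ be a compact interval which meets $(p,q)$. Let $w>0$ be $\mathcal C^1$ and $\kappa$ be continuous on $I$, with
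\begin{equation}\label{support}
w(y)\ge w(x)+w'(x)(y-x)+\kappa(x)(y-x)^2,\qquad x,y\in I,
\end{equation}
and set $d\nu=1_I\,dx/w$. Let $E\subset I$ be a finite union of disjoint nondegenerate compact intervals such that $\nu(E)=\nu([p,q])$. Give each left endpoint $x$ of these intervals the weight $(x-p)/w(x)$, and each right endpoint $x$ the weight $(q-x)/w(x)$, except that an endpoint of $I$ lying in $[p,q]$ has weight $0$. Then the sum of the weights is at least
$$
\int_{E\triangle[p,q]}\frac{\kappa\,|Q|}{w}\,d\nu .
$$
\end{lemma}

\begin{eproof}
The function $c\mapsto\nu(E\cap[c,\infty))-\nu([c,q])$ is nonpositive at the left end of $I\cap[p,q]$ and nonnegative at its right end, so it vanishes at some $c$. Then $E$ and $[p,q]$ have equal measures on each side of $c$, and an endpoint located at $c$ has a nonnegative weight. By symmetry, it is enough to prove the inequality with the sum and the integral restricted to $(c,\infty)$. There, the only negative weights are those of the right endpoints larger than $q$.

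Let $T=\nu([c,q]\setminus E)=\nu(E\cap[q,\infty))$. If $T=0$, there is no such endpoint and the integral vanishes. Otherwise, for $\tau\in(0,T)$ define $x(\tau)<q<y(\tau)$ by
$$
\nu([c,x]\setminus E)=\tau=\nu(E\cap[y,\infty)).
$$
Apart from finitely many jumps, $x'=w(x)$ and $y'=-w(y)$. Consider
$$
H=H_1+H_2,\qquad H_1=\frac{q-x}{y-x}\cdot\frac{x-p}{w(x)},\qquad H_2=\frac{y-q}{y-x}\cdot\frac{y-p}{w(y)},
$$
that is, $(y-x)H=Q(y)/w(y)-Q(x)/w(x)$. Since $(y-x)(Q'(x)+Q'(y))=2(Q(y)-Q(x))$, we obtain
$$
(y-x)^2H'=\frac{|Q(x)|}{w(x)}\big[w(y)-w(x)-w'(x)(y-x)\big]+\frac{|Q(y)|}{w(y)}\big[w(x)-w(y)-w'(y)(x-y)\big]
$$
between the jumps. By~\eqref{support}, the integral to be estimated is therefore at most
$$
\int_0^TH'\,d\tau=-H(0+)+\sum_{\text{jumps}}\big(H(\tau-)-H(\tau+)\big)+H(T-).
$$
We bound these terms by means of
$$
0\le H_1\le\frac{x-p}{w(x)},\qquad\frac{y-q}{w(y)}\le H_2\le\frac{y-p}{w(y)},
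$$
treating simultaneous jumps of $x$ and $y$ one after the other.
\begin{itemize}
\item The term $-H(0+)$ is at most the weight of the right endpoint $y(0+)=\max E$.
\item When $x$ jumps over an interval of $E$, $H_2$ increases, and $H_1$ drops by at most the weight of the left endpoint of this interval.
\item When $y$ jumps over a gap of $E$, from a left endpoint down to a right endpoint, $H_1$ increases, and $H_2$ drops by at most the sum of the weights of these two endpoints.
\item As $\tau\to T$, let $x\to x_*\le q$ and $y\to y_*\ge q$. If $x_*<q$, then $x_*$ is a left endpoint. If $y_*>q$, then $y_*$ is a left endpoint. If $x_*=y_*=q$, then $q$ is a left endpoint. Now $H$ is a convex combination of $(x-p)/w(x)$ and $(y-p)/w(y)$, with coefficients proportional to $q-x$ and $y-q$. So in all cases $H(T-)$ is at most the total weight of the left endpoints in $[x_*,y_*]$.
\end{itemize}
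No endpoint has been used twice, and every right endpoint larger than $q$ has been used. The lemma follows.
\end{eproof}

\subsection{Proof of Theorem~\ref{thm-gen}}

We use the localization lemma of L.~Lov\'asz and M.~Simonovits~\cite{LS}: \emph{if $g$ and $h$ are lower semicontinuous integrable functions on $\R^n$ with positive integrals, then there are points $a,b\in\R^n$ and an affine function $\ell:[0,1]\to[0,\infty)$ such that}
$$
\int_0^1g\big((1-\theta)a+\theta b\big)\,\ell(\theta)^{n-1}d\theta>0,\qquad\int_0^1h\big((1-\theta)a+\theta b\big)\,\ell(\theta)^{n-1}d\theta>0 .
$$

Suppose that~\eqref{flow} fails at some time $t_1$. If $A'$ is a small enough open neighbourhood of $A$, and $C$ is the closure of $e^{-t_1}A'+(1-e^{-t_1})B$, then $\mu(A')>\mu(B)$ and $\mu_{t_1}(C)<\mu_{t_1}(B)$. We apply the lemma to
$$
g=(1_{A'}-1_B)\,\frac{d\mu}{dx},\qquad h=(1_{\mathrm{int}B}-1_C)\,\frac{d\mu_{t_1}}{dx}.
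$$
The segment $I=[a,b]$ meets both the interior and the complement of $B$. After shortening it slightly, we may assume that $\ell>0$ on $I$. We identify the line through $I$ isometrically with $\R$. It meets $B$ along an interval $[p,q]$, and on it $Q(x)=(x-p)(x-q)$. Let $z_t$ be the restriction to this line of $|x|^2+(e^t-1)Q$, a quadratic polynomial with leading coefficient $e^t$. Set
$$
\mathcal V(x,z)=\frac{\W(x,z)^n}{\ell(x)^{n-1}},\qquad w_t(x)=\mathcal V(x,z_t(x)),\qquad d\nu_t=\frac{1_I\,dx}{w_t}.
$$
Then $\nu_{t_1}(C)<\nu_{t_1}([p,q])$, and $A'\cap I$ contains a finite union $E$ of compact intervals with $\nu_0(E)>\nu_0([p,q])$.

The function $(u,\ell)\mapsto u^n/\ell^{n-1}$ is convex on $(0,\infty)^2$ and increasing in $u$, so $\mathcal V$ is convex. Its tangent inequality at $(x,z_t(x))$ shows that $w_t$ satisfies~\eqref{support} with $\kappa_t(x)=e^t\,\partial_z\mathcal V(x,z_t(x))$. Moreover $\partial_tw_t=\kappa_tQ$.

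For $\e>0$ let
$$
E_t=I\cap\big(e^{-t}E+(1-e^{-t})[p-\e,q+\e]\big),\qquad\delta(t)=\nu_t(E_t)-\nu_t([p,q]).
$$
The function $\delta$ is continuous and $\delta(0)>0$. As long as they are not stopped by the ends of $I$, the left endpoints of $E_t$ move with velocity $p-\e-x$ and the right endpoints with velocity $q+\e-x$. Assume that $\delta(t)=0$, and discard the isolated points of $E_t$. Since $0<\nu_t(E_t)<\nu_t(I)$, the set $E_t$ has an endpoint $\bar x$ in the interior of $I$. Hence the lower right derivative of $\delta$ at $t$ is at least
$$
\frac{\e}{w_t(\bar x)}+(\text{sum of the weights of the endpoints of }E_t)-\int_{E_t\triangle[p,q]}\frac{\kappa_t|Q|}{w_t}\,d\nu_t,
$$
which is positive by Lemma~\ref{lem-1d}. So $\delta$ never becomes negative. Letting $\e\to0$ in $\delta(t_1)\ge0$ gives $\nu_{t_1}(C)\ge\nu_{t_1}([p,q])$, a contradiction. This proves~\eqref{flow}.

If $A$ is a smooth compact domain, the boundary of $e^{-t}A+(1-e^{-t})B$ has normal velocity $r-(x-x_0)\cdot\mathbf n$ at $t=0$. When $\mu(A)=\mu(B)$, differentiating~\eqref{flow} at $t=0$ thus gives~\eqref{deficit}. A bounded set of finite perimeter is a limit, in measure and in perimeter, of uniformly bounded smooth domains~\cite[Th.~13.8]{Ma}. We compare each of them with the ball of the same measure centered at $x_0$, and pass to the limit.~$\rhd$

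\section{Isoperimetric sets of the Cauchy and Barenblatt measures}\label{sec2}

\begin{thm}[Isoperimetric sets]\label{thm-iso}
Let $n\ge1$. The following sets and their complements are isoperimetric.
\begin{enumerate}
\item[(i)] For $\mu_\beta$ with $\beta\ge n$: the half-spaces bounded by a hyperplane through $0$, the balls $B(x_0,r)$ with $r^2=|x_0|^2+1$, and the balls $B(0,r)$ with $r\ge1$.
\item[(ii)] For $\eta_\beta$ with $\beta>0$: the same half-spaces, and the balls $B(x_0,r)$ with $r^2=|x_0|^2-1$.
\item[(iii)] For $\mu_\beta$ with $n/2<\beta<n$: the balls $B(0,r)$ of measure at least $1/2$.
\end{enumerate}
In each case, the measures of these sets and of their complements take all values in $(0,1)$.
\end{thm}

The standard Cauchy measure corresponds to $\beta=(n+1)/2$. In the plane, for instance, the theorem gives the sharp inequality
$$
\Per_{\mu_{3/2}}(A)\ge u^2\sqrt{1-u^2},\qquad u=\min\{\mu_{3/2}(A),\,1-\mu_{3/2}(A)\}.
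$$
The non-centered balls in (i) are the stereographic images of hemispheres. The balls in (ii) meet the unit sphere orthogonally, as for the uniform measure~\cite{BS}. In the Gaussian scaling $\beta\to\infty$, both families flatten into half-spaces. We do not address the uniqueness of the isoperimetric sets.

\subsection{Proof of Theorem~\ref{thm-iso}, cases (i) and (ii)}\label{sec21}

Let $\mu$ be the measure under consideration, and $f(z)=(1+z)^{-\beta}$ or $f(z)=(1-z)_+^\beta$, up to normalization. Let $B$ be one of the listed balls. We first check that~\eqref{radial} holds for every $A$ with $\mu(A)=\mu(B)$.

In case (i), $f^{-1/n}$ is convex on $(-1,\infty)$ because $\beta\ge n$. To the left of any given $z_0\in(-1,0)$ we replace it by the exponential function with the same value and derivative at $z_0$. This does not change $\mu$, so~\eqref{radial} holds for bounded sets.

In case (ii), $f^{-1/n}$ is convex on $(-\infty,1)$. We continue it affinely to the right of $1-1/j$, and obtain functions $f_j$ with $f_j\to f$ uniformly and $f_j'\to f'$ in $L^1(0,\infty)$. If $A$ is relatively compact in the open unit ball, then its measure and its perimeter are the same for $f_j$ and $f$ when $j$ is large. We apply~\eqref{radial} to $f_j$ and to the ball with center $x_0$ and the right measure, and let $j\to\infty$.

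In both cases a general set $A$ is the limit of the sets $A\cap B(0,\rho)$, as $\rho\to\infty$ or $\rho\uparrow1$. Their perimeters are at most $\Per_\mu(A)+\Per_\mu(B(0,\rho))=\Per_\mu(A)+o(1)$. Adjusting the radius of $B$ once more, we obtain~\eqref{radial} for $A$.

Now, for the balls with $r^2=|x_0|^2\pm1$, the function $(z+r^2-|x_0|^2)f'(z)$ equals $\mp\beta f(z)$. The right-hand side of~\eqref{radial} then vanishes, and $B$ is isoperimetric. For $B=B(0,r)$ in case (i), this right-hand side equals
$$
\beta\,(r^2-1)\int(1_A-1_B)\Big(\frac1{1+r^2}-\frac1{1+|x|^2}\Big)d\mu,
$$
which is nonnegative for $r\ge1$.

As $x_0\to\infty$ along a ray, the balls with $r^2=|x_0|^2\pm1$ tend to a half-space $H$ of measure $1/2$. A set $A$ of measure $1/2$ can be given the measure of these balls by adding or removing a small ball, at a cost $o(1)$ in perimeter. So $\Per_\mu(A)\ge\Per_\mu(H)$ by lower semicontinuity. Finally, by continuity, the measures of the listed balls cover $(1/2,1)$ in case (i) and $(0,1/2)$ in case (ii).~$\rhd$

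\subsection{Proof of Theorem~\ref{thm-iso}, case (iii)}

For $\beta<n$ the convexity assumption fails. Nor is $\mu_\beta$ a Lipschitz image of $\mu_n$, since its tails are heavier. We shall see that a suitable truncation of $\mu_\beta$ is such an image, with no loss at the given ball.

Let $P_\beta(v)$ be the $\mu_\beta$-perimeter of the centered ball of $\mu_\beta$-measure $v$. The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{lem-touch}
Let $n/2<\beta<n$ and $v\in(0,1)$. There exist $\theta\in(v,1]$ and $L>0$ such that
\begin{equation}\label{touch}
L\,P_\beta(u)\ge\theta\,P_n(u/\theta),\qquad0<u<\theta,
\end{equation}
with equality at $u=v$.
\end{lemma}

Let $\mu_\beta(A)=v\ge1/2$, and let $D$ be the centered open ball with $\mu_\beta(D)=\theta$ (or $D=\R^n$ if $\theta=1$). Let $T:\R^n\to D$ be the radial increasing map which sends $\theta\mu_n$ onto the restriction of $\mu_\beta$ to $D$. Its radial derivative takes the values $\theta P_n(u/\theta)/P_\beta(u)\le L$, and $T(0)=0$. Hence $T$ is $L$-Lipschitz, and
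$$
L\,\Per_{\mu_\beta}(A)\ge\theta\,\Per_{\mu_n}(T^{-1}A).
$$
Since $v\ge1/2$, we have
$$
\theta-v\le v-(1-\theta)\le\mu_\beta(A\cap D)\le v .
$$
So $u=\mu_n(T^{-1}A)$ satisfies $\max\{u,1-u\}\le v/\theta$. The measure $\mu_n$ is invariant under $x\mapsto x/|x|^2$, so the unit ball has measure $1/2$. By case (i), $\Per_{\mu_n}(T^{-1}A)\ge P_n(\max\{u,1-u\})$. Finally $P_n$ decreases on $[1/2,1)$, because $s^{n-1}(1+s^2)^{-n}$ decreases for $s\ge1$. Therefore
$$
L\,\Per_{\mu_\beta}(A)\ge\theta\,P_n(v/\theta)=L\,P_\beta(v).
$$
This completes the proof of Theorem~\ref{thm-iso}.~$\rhd$

\subsection{An application to concentration}

The neighbourhoods of the non-centered balls of Theorem~\ref{thm-iso} do not belong to the same family, so one cannot simply integrate the isoperimetric inequality along them. The exact bound is given by~\eqref{flow}.

\begin{coro}[Concentration inequality]\label{coro-conc}
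Let $s>0$ and $B=B(x_0,r)$. Assume either that $\mu=\mu_\beta$ with $\beta\ge n$ and $r(r+s)=|x_0|^2+1$, or that $\mu=\eta_\beta$ and $r(r+s)=|x_0|^2-1$. Then every Borel set $A$ with $\mu(A)\ge\mu(B)>0$ satisfies $\mu(A^s)\ge\mu(B^s)$.
\end{coro}

\begin{eproof}
By considering compact subsets of $A^\e$ and letting $\e\to0$, we may assume that $A$ is compact and $\mu(A)>\mu(B)$. Let $\lambda=e^{-t}=r/(r+s)$. The approximations of Section~\ref{sec21}, with $z_0=\lambda-1$, show that~\eqref{flow} holds for the density $f(|x|^2+(e^t-1)Q)$. The homothety $h(x)=x_0+\lambda(x-x_0)$ maps $A^s$ onto $\lambda A+(1-\lambda)B$ and $B^s$ onto $B$. Moreover
$$
z:=|h(x)|^2+(e^t-1)\,Q(h(x))=\lambda|x|^2+(1-\lambda)\big(|x_0|^2-r(r+s)\big).
$$
Thus $1\pm z=\lambda(1\pm|x|^2)$, and $\mu_t$ is proportional to the image of $\mu$ by $h$.
\end{eproof}

\section{Ehrhard inequalities}\label{sec3}

In this section $k\ge2$, $\alpha_1,\dots,\alpha_k>0$, and $A_1,\dots,A_k\subset\R^n$ are Borel sets with $0<\gamma(A_i)<1$. Sums run over $1\le i\le k$ unless otherwise stated.

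\begin{thm}[Dimensional Ehrhard inequality]\label{thm-ehr}
Assume that $\sum\alpha_i<1$, and let $e$ be a unit vector. There are unique $b\ge0$ and $r_1,\dots,r_k>0$ such that the balls $B_i=B(be/r_i,r_i)$ satisfy $\gamma(B_i)=\gamma(A_i)$ and
$$
\Big(\sum\alpha_ir_i\Big)\Big(\sum\frac{\alpha_i}{r_i}\Big)\le1,\qquad\text{with equality if }b>0 .
$$
For these balls,
\begin{equation}\label{ehr}
\gamma\Big(\sum\alpha_iA_i\Big)\ge\gamma\Big(\sum\alpha_iB_i\Big).
\end{equation}
If equality holds, then for some choice of $e$ each $A_i$ coincides with $B_i$ up to a null set.
\end{thm}

Inequality~\eqref{ehr} connects the Ehrhard and the Brunn-Minkowski inequalities. If the $\alpha_i$ are scaled so that their sum tends to $1$, and the $\gamma(A_i)$ are not all equal, then $b\to\infty$ and the balls become parallel half-spaces. If the $\alpha_i$ are equal and small, and the sets are $\e A_i$ with $A_i$ compact and $\e\to0$, then $b=0$ and the limit is the Brunn-Minkowski inequality for the Lebesgue measure. The equality cases of~\eqref{EB} itself are due to Y.~Shenfeld and R.~van Handel~\cite{SvH}.

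\begin{coro}[Arbitrary coefficients]\label{coro-all}
For all $\alpha_i>0$, the minimum of $\gamma(\sum\alpha_iA_i)$ among sets of given measures is attained
\begin{itemize}
\item by balls, if $\sum\alpha_i<1$;
\item by parallel half-spaces, if~\eqref{range} holds;
\item by the complement of a ball for $A_j$ and balls for the other sets, if $\alpha_j>1+\sum_{i\ne j}\alpha_i$.
\end{itemize}
\end{coro}

\begin{eproof}
Only the last case remains, say with $j=1$. We may assume that $\gamma(\sum\alpha_iA_i)<1$. Let $D$ be a Borel subset of the complement of $\sum\alpha_iA_i$, with the same measure as this complement. The set $\alpha_1^{-1}(D-\sum_{i\ge2}\alpha_iA_i)$ is disjoint from $A_1$, and is a combination of $D,-A_2,\dots,-A_k$ whose coefficients add up to less than $1$. Let $\psi(\gamma(D))$ be the lower bound on its measure given by~\eqref{ehr}, so that $\psi(\gamma(D))\le1-\gamma(A_1)$. The function $\psi$ is continuous and increasing by Lemma~\ref{lem-model} below, and clearly tends to $1$ at $1$. So $\gamma(D)\le d$, where $\psi(d)=1-\gamma(A_1)$.

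Conversely, take extremal balls $D',-B_2,\dots,-B_k$ for the measures $d,\gamma(A_2),\dots,\gamma(A_k)$, and let $B_1$ be the complement of the ball $\alpha_1^{-1}(D'-\sum_{i\ge2}\alpha_iB_i)$. Then $\gamma(B_1)=\gamma(A_1)$, and $\sum\alpha_iB_i$ is disjoint from $D'$. Its measure is thus at most $1-d$.
\end{eproof}

As in~\cite{Bo03,BaHu}, the proof of Theorem~\ref{thm-ehr} applies a minimum principle to heat extensions of the sets. Here each set has its own time variable, and~\eqref{EB} serves as a boundary condition. At a minimum, the first-order conditions in time determine the second moments of the sets, and the second-order condition in space bounds their barycenters from below. Only balls satisfy both constraints, by the Neyman-Pearson argument. Translations and the maximality of the barycenter are also used for the Gaussian perimeter in~\cite{BBJ}.

\subsection{Useful facts on the Gaussian measure of balls}

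Let $\gamma_t$ be the centered Gaussian measure with covariance $t\,\mathrm{Id}_n$, and let
$$
M(a,r,t)=\gamma_t(B(ae,r)),\qquad p=\partial_rM>0,\qquad m=\partial_tM,\qquad\xi(b)=\frac{\int_{S^{n-1}}\omega_1e^{b\omega_1}d\omega}{\int_{S^{n-1}}e^{b\omega_1}d\omega}.
$$
The function $\xi$ is strictly increasing, and $\xi(0)=0$. Writing $\partial_aM$ and $p$ as integrals over the boundary of the ball, and then using $M(\lambda a,\lambda r,\lambda^2t)=M(a,r,t)$, we get
\begin{equation}\label{derM}
\partial_aM=-\xi(ar/t)\,p,\qquad2t\,m=-\big(r-a\,\xi(ar/t)\big)\,p .
\end{equation}
Also $p\le n/\sqrt t$, since $\sum_j|\omega_j|\ge1$ on $S^{n-1}$ and a line meets a sphere at most twice.

Let $\T$ be the set of $t=(t_0,\dots,t_k)\in(0,\infty)^{k+1}$ such that $\sum\sqrt{t_i}<\sqrt{t_0}$. The following lemma describes the problem restricted to balls. It is proved in Appendix~\ref{appB}.

\begin{lemma}\label{lem-model}
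For $(v,t)\in(0,1)^k\times\T$ there are unique $b\ge0$ and $r_1,\dots,r_k>0$ such that, with
$$
\sigma_i=t_i/r_i,\qquad r_0=\sum r_i,\qquad\sigma_0=\sum\sigma_i,\qquad a_i=b\,\sigma_i\quad(0\le i\le k),
$$
one has $M(a_i,r_i,t_i)=v_i$ for $i\ge1$, and $r_0\sigma_0\le t_0$ with equality if $b>0$. Let $F(v,t)=M(a_0,r_0,t_0)$, and let $p_i,m_i$ be the values of $p,m$ at $(a_i,r_i,t_i)$. Then:
\begin{enumerate}
\item[(i)] $F(v,t)\le\gamma_{t_0}(\sum B_i)$ for all balls $B_i$ with $\gamma_{t_i}(B_i)\ge v_i$;
\item[(ii)] $F$ is $\mathcal C^1$, and $dF=m_0\,dt_0+\sum\frac{p_0}{p_i}(dv_i-m_i\,dt_i)$;
\item[(iii)] if $b>0$, then $F$ is smooth near $(v,t)$, and
$$
S:=2\sigma_0^2m_0-2\sum\frac{p_0}{p_i}\sigma_i^2m_i=\xi(b)^2\sum_{i,j=1}^k\sigma_i\sigma_j\,p_ip_j\,\partial_{v_i}\partial_{v_j}F<0 .
$$
\end{enumerate}
\end{lemma}

Exhausting parallel half-spaces by balls in (i), we obtain
\begin{equation}\label{half}
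F(v,t)\le\Phi\Big(\sum\sqrt{t_i/t_0}\;\Phi^{-1}(v_i)\Big).
\end{equation}
For $t=(1,\alpha_1^2,\dots,\alpha_k^2)$ and $v_i=\gamma(A_i)$, the balls $B(a_ie,r_i)$ of the lemma are the balls $\alpha_iB_i$ of Theorem~\ref{thm-ehr}. This gives the existence and uniqueness stated there. Moreover~\eqref{ehr} will follow from
\begin{equation}\label{main}
\gamma_{t_0}\Big(\sum A_i\Big)\ge F\big(\gamma_{t_1}(A_1),\dots,\gamma_{t_k}(A_k),t\big),\qquad t\in\T,
\end{equation}
applied to the sets $\alpha_iA_i$.

\subsection{A minimum principle}

Let $f_0,\dots,f_k:\R^n\to[0,1]$ be measurable, where $f_1,\dots,f_k$ are neither almost everywhere $0$ nor almost everywhere $1$. The functions $u_i(x,t)=\int f_i(x+y)\,d\gamma_t(y)$ solve $2\partial_tu_i=\Delta u_i$. For $\e\ge0$ we define on $(\R^n)^k\times\T$
$$
G(x,t)=u_0\Big(\sum x_i,t_0\Big)+\e t_0-F\big(u_1(x_1,t_1),\dots,u_k(x_k,t_k),t\big).
$$

\begin{lemma}\label{lem-min}
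Assume that $G$ attains its minimum at $(x,t)$, and use the notation of Lemma~\ref{lem-model} for $v_i=u_i(x_i,t_i)$. Then there is a unit vector $e$ such that $f_i(x_i+\cdot)=1_{B(a_ie,r_i)}$ almost everywhere, for all $i\ge1$.
\end{lemma}

\begin{eproof}
By Lemma~\ref{lem-model}(ii), the first-order conditions read
$$
\partial_tu_0=m_0-\e,\qquad\partial_tu_i=m_i,\qquad\nabla u_i/p_i=\nabla u_0/p_0\qquad(i\ge1).
$$
So $\nabla u_i=\theta p_ie$ for some $\theta\ge0$ and some unit vector $e$. We claim that $\theta\ge\xi(b)$. This is clear if $b=0$. If $b>0$, the Laplacian at $z=0$ of $z\mapsto G(x_1+\sigma_1z,\dots,x_k+\sigma_kz,t)$ is nonnegative. By Lemma~\ref{lem-model}(iii) and the heat equation, it equals
$$
S-2\e\sigma_0^2-\frac{\theta^2}{\xi(b)^2}\,S .
$$
Since $S<0$, the claim follows.

Now
$$
\int y\,f_i(x_i+y)\,d\gamma_{t_i}=t_i\nabla u_i,\qquad\int|y|^2f_i(x_i+y)\,d\gamma_{t_i}=nt_iu_i+2t_i^2\,\partial_tu_i .
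$$
The same formulas hold for $1_{B(a_ie,r_i)}$, with $v_i$, $\xi(b)p_ie$ and $m_i$ in place of $u_i$, $\nabla u_i$ and $\partial_tu_i$. Hence
$$
\int\big(f_i(x_i+y)-1_{B(a_ie,r_i)}(y)\big)\big(r_i^2-|y-a_ie|^2\big)\,d\gamma_{t_i}(y)=2a_it_ip_i\,\big(\theta-\xi(b)\big)\ge0 .
$$
The integrand is nonpositive because $0\le f_i\le1$. So it vanishes almost everywhere.
\end{eproof}

\subsection{Proof of Theorem~\ref{thm-ehr}}

By inner regularity and the continuity of $F$, it is enough to prove~\eqref{main} for compact sets of positive measure.

\medskip
\noindent{\bf 1. Two sets.} Let $\e\in(0,1)$, $f_i=(1-\e)1_{A_i}$ for $i=1,2$, and $f_0=1_{(A_1+A_2)^\e}$. We show that $G\ge0$; then~\eqref{main} follows by taking $x=0$ and $\e\to0$. By Lemma~\ref{lem-min}, $G$ has no minimum, since $f_1$ is not an indicator function. It is therefore enough to prove that the set $\{G\le-\delta\}$ is compact for every $\delta>0$. Let $(x,t)$ belong to it, and let $v_i=u_i(x_i,t_i)$. First of all $t_0\le1/\e$, since $F\le1$.

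There exists $\ell=\ell(n,\e)$ such that
$$
\gamma(B(y,\ell))\ge(1-\e)\,\gamma(\{z:|z|\ge|y|\}),\qquad y\in\R^n.
$$
Indeed $\ell=2$ works for large $y$, as $\gamma(B(y,2))\ge c_ne^{-(|y|-1)^2/2}$, while for bounded $y$ the left-hand side tends uniformly to $1$ as $\ell\to\infty$. Let $y_i$ be a point of $A_i-x_i$ closest to the origin. Then $B_i=B(y_i,\ell\sqrt{t_i})$ satisfies $\gamma_{t_i}(B_i)\ge v_i$.

\begin{itemize}
\item \emph{$t_0$ is bounded below.} If $\ell\sqrt{t_0}\le\e$, then $B_1+B_2\subset(A_1+A_2)^\e-x_1-x_2$. Hence $F\le u_0$ by Lemma~\ref{lem-model}(i), which is excluded.

\item \emph{$t_1$ and $t_2$ are bounded below.} Since $t_2<t_0$, the density of $\gamma_{t_0}(y_1+\cdot)$ with respect to $\gamma_{t_2}$ is an increasing function of the distance to some point. Let $B$ be the ball centered at this point with $\gamma_{t_2}(B)=\gamma_{t_2}(A_2-x_2)$. Then $\gamma_{t_0}(y_1+B)\le\gamma_{t_0}(y_1+A_2-x_2)\le u_0$. By Lemma~\ref{lem-model}(i) and the bound on $p$,
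$$
F\le\gamma_{t_0}(B_1+B)\le u_0+n\ell\sqrt{t_1/t_0}.
$$
So $n\ell\sqrt{t_1/t_0}\ge\delta$, and the same holds for $t_2$.

\item \emph{$x$ is bounded.} We have $F\ge\delta$ and $v_i\le1-\e$. By~\eqref{half} and the previous point, $v_1$ and $v_2$ are bounded below by a positive constant. The sets $A_i$ are compact and $t_i\le1/\e$, so $x_1$ and $x_2$ are bounded.

\item \emph{$t$ stays away from the rest of $\partial\T$.} At a limit point with $\sqrt{t_0}=\sqrt{t_1}+\sqrt{t_2}$, the bound~\eqref{half} would give $u_0\le\Phi\big(\sum\sqrt{t_i/t_0}\,\Phi^{-1}(v_i)\big)-\delta$. This contradicts~\eqref{EB} for the sets $(A_i-x_i)/\sqrt{t_i}$.
\end{itemize}

\noindent{\bf 2. Any number of sets.} Fix $b\ge0$. We say that a compact set $A$ dominates $(r,\sigma)\in(0,\infty)^2$ if $\gamma_{r\sigma}(A)\ge M(b\sigma,r,r\sigma)$. If $A$ dominates $(r,\sigma)$ and $A'$ dominates $(r',\sigma')$, then $A+A'$ dominates $(r+r',\sigma+\sigma')$. Indeed, if $\sigma/r\ne\sigma'/r'$, then $\sqrt{r\sigma}+\sqrt{r'\sigma'}<\sqrt{(r+r')(\sigma+\sigma')}$, and the claim follows from Step~1 since $F$ increases with $v$. Otherwise these square roots add up exactly, the three values of $M$ coincide by scaling, and the claim follows from~\eqref{EB}.

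Now take $b,r_i,\sigma_i$ from Lemma~\ref{lem-model}, with $v_i=\gamma_{t_i}(A_i)$. By induction, $C=\sum A_i$ dominates $(r_0,\sigma_0)$. This is~\eqref{main} if $r_0\sigma_0=t_0$. Otherwise $b=0$, and the density $\phi(|y|)$ of $\gamma_{t_0}$ with respect to $\gamma_{r_0\sigma_0}$ increases with $|y|$. Then
$$
\int\big(1_C-1_{B(0,r_0)}\big)\,d\gamma_{t_0}\ge\phi(r_0)\int\big(1_C-1_{B(0,r_0)}\big)\,d\gamma_{r_0\sigma_0}\ge0,
$$
which is again~\eqref{main}.

\medskip
\noindent{\bf 3. Equality.} Take $f_i=1_{\alpha_iA_i}$, $f_0=1_{\sum\alpha_iA_i}$ and $\e=0$. By~\eqref{main} for the translates of the sets, $G\ge0$ everywhere. Equality in~\eqref{ehr} means that $G$ vanishes at $x=0$, $t=(1,\alpha_1^2,\dots,\alpha_k^2)$. Lemma~\ref{lem-min} then identifies the sets.~$\rhd$

\appendix

\section{Proof of Lemma~\ref{lem-touch}}\label{appA}

For $\beta>n/2$ and $\tau<0$ let $\Lambda_\beta(\tau)=\log P_\beta(e^\tau)$. Inequality~\eqref{touch} says that a translate of the graph of $\Lambda_n$ touches the graph of $\Lambda_\beta$ from below. We shall prove that both functions are concave, and compare their second derivatives at points of equal slope.

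Let $\nu(s)=c\,s^{n-1}(1+s^2)^{-\beta}$ be the density of $|x|$ under $\mu_\beta$, so that $e^\tau=\int_0^s\nu$ and $\Lambda=\Lambda_\beta=\log\nu(s)$. Set
$$
h=-\nu'/\nu,\qquad\lambda=ds/d\tau=e^\tau/\nu,\qquad h_1=\lambda h,\qquad h_2=\lambda^2h',\qquad h_3=\lambda^3h''.
$$
Since $d\lambda/d\tau=\lambda(1+h_1)$,
\begin{equation}\label{derL}
\Lambda'=-h_1,\qquad\Lambda''=-h_1(1+h_1)-h_2,\qquad\Lambda'''=(1+2h_1)\Lambda''-2(1+h_1)h_2-h_3 .
\end{equation}
With $N=n-1$, $y=\lambda/s$, $w=2\lambda s/(1+s^2)$ and $K=\beta w$, we have
\begin{equation}\label{hs}
h_1=K-Ny,\qquad h_2=K(y-w)+Ny^2,\qquad h_3=Kw(2w-3y)-2Ny^3,
\end{equation}
and
\begin{equation}\label{adm}
K>0,\qquad0<w<2y,\qquad2K>Nw .
\end{equation}
Note that~\eqref{adm} implies $J:=K+N(3y-2w)>0$.

\medskip
\noindent{\bf 1. Behaviour as $\tau\to-\infty$.} Multiplying $\nu$ or $s$ by a constant only translates the graph of $\Lambda$. In this step we may thus take
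$$
\nu=n\,s^{n-1}(1+s^2/\beta)^{-\beta}=n\,s^{n-1}\Big(1-s^2+\tfrac12\big(1+\tfrac1\beta\big)s^4+\cdots\Big).
$$
Then $\rho=e^{\tau/n}=s\big(1-\frac{s^2}{n+2}+(c_n+\frac1{2(n+4)\beta})s^4+\cdots\big)$ and $\nu=n\rho^{n-1}\,d\rho/ds$. With $\zeta=e^{2\tau/n}$ we get a convergent expansion
$$
\Lambda=\log n+\Big(1-\frac1n\Big)\tau-a\zeta+b_\beta\zeta^2+\cdots,\qquad a=\frac3{n+2},\qquad b_\beta=c_n'+\frac5{2(n+4)\beta},
$$
where $c_n$ and $c_n'$ depend on $n$ only. Hence $j=\frac n2(1-\frac1n-\Lambda')$ tends to $0$ from above, and
\begin{equation}\label{start}
\frac{n^2}4\,\Lambda''=-j+\frac{2b_\beta}{a^2}\,j^2+O(j^3).
\end{equation}

\noindent{\bf 2. Concavity.} By~\eqref{start}, $\Lambda''<0$ near $-\infty$. Suppose that $\Lambda''$ has a first zero, so that $\Lambda'''\ge0$ there. The function $1/\nu$ is proportional to $U^n/s^{n-1}$, where $U=(1+s^2)^{\beta/n}$ satisfies $U''>0$. Hence $(1/\nu)''>0$, that is, $h_2+h_1^2>0$. At a zero of $\Lambda''$ this gives $h_1<0$. Moreover, by~\eqref{derL} and~\eqref{hs},
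$$
h_1\Lambda'''=2h_2^2-h_1h_3=K\,y\,(2y-w)\,J>0 .
$$
So $\Lambda'''<0$, a contradiction. Therefore $\Lambda''<0$ everywhere. Since $\Lambda\to-\infty$ as $\tau\to0$, the slope $\Lambda'$ ranges over $(-\infty,1-1/n)$. We can write $\Lambda_\beta''=\Xi_\beta(\Lambda'_\beta)$, for a smooth negative function $\Xi_\beta$ on this interval.

\medskip
\noindent{\bf 3. For given $h_1$ and $h_2$, the value of $h_3$ increases strictly with $\beta$.} By~\eqref{hs}, $K=h_1+Ny$ and $Kw=Ky+Ny^2-h_2$ are functions of $y$. The set of $y>0$ for which~\eqref{adm} holds is an interval. Indeed $K$, and
$$
K(2y-w)=h_1y+h_2,\qquad K(2K-Nw)=2h_1^2+3Nh_1y+Nh_2,
$$
are affine in $y$, and $Kw$ is increasing where $K>0$, with derivative $K+3Ny$. On this interval,
$$
\frac{d\beta}{dy}=\frac d{dy}\,\frac Kw=-\frac J{w^2}<0
$$
and, using $K>Nw/2$,
$$
\frac{dh_3}{dy}=K(w-3y)+N(12yw-2w^2-15y^2)<-\frac{3N}2\,(2y-w)(5y-w)\le0 .
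$$
Both $\beta$ and $h_3$ are strictly decreasing in $y$, which proves the assertion.

\medskip
\noindent{\bf 4. Conclusion.} Let $\beta<n$. Then $b_\beta>b_n$, so $\Xi_\beta>\Xi_n$ near $1-1/n$ by~\eqref{start}. Suppose that $\Xi_\beta-\Xi_n$ vanishes somewhere. At its largest zero $\Xi_\beta'\ge\Xi_n'$, and hence $\Lambda_\beta'''\le\Lambda_n'''$ at the corresponding points, since $\Lambda'''=\Xi\,\Xi'$ and $\Xi<0$. By~\eqref{derL}, the values of $h_1$ and $h_2$ at these two points are the same, and $h_3$ is at least as large for $\beta$ as for $n$. This contradicts Step~3. So $\Xi_\beta>\Xi_n$ everywhere.

Choose $\theta>v$ such that $\Lambda_n'(\log(v/\theta))=\Lambda_\beta'(\log v)$, and $L$ such that~\eqref{touch} is an equality at $v$. The function $\Lambda_\beta'(\tau)-\Lambda_n'(\tau-\log\theta)$ has a positive derivative at each of its zeros, so it has the sign of $\tau-\log v$. This gives~\eqref{touch} for $u<\min\{1,\theta\}$. Finally $P_\beta(u)\to0$ as $u\to1$, which forces $\theta\le1$.~$\rhd$

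\section{Proof of Lemma~\ref{lem-model}}\label{appB}

{\bf Existence and uniqueness.} For $a\ge0$ and $i\ge1$ define $R_i(a)$ by $M(a,R_i(a),t_i)=v_i$. By~\eqref{derM}, $R_i'=\xi(aR_i/t_i)$, so $R_i$ is increasing and convex. Also $R_i(a)-a$ is bounded, because $B(ae,r)$ contains $\{|y|\le r-a\}$ and is disjoint from $\{|y|<a-r\}$.

For any $b\ge0$ let $a_i(b)$ solve $aR_i(a)=bt_i$, and let $r_i(b)=R_i(a_i(b))$ and $\hat r_i=r_i/\sqrt{t_i}$. These functions are smooth in $(b,v,t)$, and
$$
a_i'=\frac{t_i}{r_i+\xi(b)a_i}>0,\qquad r_i'=\xi(b)\,a_i',\qquad\frac{\hat r_i'}{\hat r_i}=\frac{\xi(b)}{\hat r_i^2+b\,\xi(b)},\qquad\hat r_i\sim\sqrt b\quad\text{as }b\to\infty .
$$
Consider
$$
\Pi(b)=r_0\sigma_0=\frac12\sum_{i,j=1}^k\sqrt{t_it_j}\,\Big(\frac{\hat r_i}{\hat r_j}+\frac{\hat r_j}{\hat r_i}\Big).
$$
If all the $v_i$ are equal, then $\Pi\equiv(\sum\sqrt{t_i})^2<t_0$. Otherwise $\Pi'<0$ on $(0,\infty)$, since the larger of $\hat r_i$ and $\hat r_j$ has the smaller logarithmic derivative, and $\Pi$ tends to the same constant at infinity. So there is a unique $b_*\ge0$ such that $\Pi(b_*)\le t_0$, with equality if $b_*>0$. Moreover $\Pi>t_0$ on $[0,b_*)$ and $\Pi<t_0$ on $(b_*,\infty)$. It follows that $b_*$ is continuous in $(v,t)$. It is smooth where it is positive, by the implicit function theorem.

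\medskip
\noindent{\bf Proof of (i).} Let $F_b=M(\sum a_i(b),\sum r_i(b),t_0)$. By~\eqref{derM},
$$
\partial_bF_b=p_0\,\big[\xi(b)-\xi(b\,\Pi(b)/t_0)\big]\sum a_i'(b),
$$
so that $F=F_{b_*}=\min_bF_b$. Let $c_i$ be the distance from the origin to the center of $B_i$, and choose $b$ such that $\sum a_i(b)=\sum c_i$. The radius of $B_i$ is at least $R_i(c_i)\ge r_i(b)+\xi(b)(c_i-a_i(b))$, by convexity. Thus the ball $\sum B_i$ has radius at least $\sum r_i(b)$, and its center is at distance at most $\sum a_i(b)$ from the origin. Its measure is at least $F_b\ge F$.

\medskip
\noindent{\bf Proof of (ii).} If $b$ and $b'$ are the minimisers at two points $\omega=(v,t)$ and $\omega'$, then
$$
F_{b'}(\omega')-F_{b'}(\omega)\le F(\omega')-F(\omega)\le F_b(\omega')-F_b(\omega).
$$
As $b_*$ is continuous, $F$ is $\mathcal C^1$ and may be differentiated at fixed $b=b_*$. There $a_ir_i/t_i=b$ for $0\le i\le k$. The formula follows from
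$$
dv_i=p_i\big(dr_i-\xi(b)\,da_i\big)+m_i\,dt_i,\qquad dF=p_0\sum\big(dr_i-\xi(b)\,da_i\big)+m_0\,dt_0 .
$$

\noindent{\bf Proof of (iii).} Let $b=b_*>0$, so that $t_i=r_i\sigma_i$ for $0\le i\le k$. For $z\in\R^n$ set
$$
\bar u_i(z)=M(\sigma_i|be-z|,r_i,t_i)=\gamma_{t_i}\big(B(a_ie,r_i)-\sigma_iz\big).
$$
The parameters associated with $(\bar u_1(z),\dots,\bar u_k(z),t)$ are $|be-z|$ and the same radii $r_i$. Hence
$$
F(\bar u_1(z),\dots,\bar u_k(z),t)=\bar u_0(z).
$$
At $z=0$ we have $\nabla\bar u_i=\sigma_i\,\xi(b)\,p_i\,e$ and $\Delta\bar u_i=2\sigma_i^2m_i$. Taking the Laplacian of the last identity shows that the two expressions for $S$ are equal. Finally $2m_i=-p_i\,(1/\sigma_i-b\,\xi(b)/r_i)$ by~\eqref{derM}, so that
$$
S=p_0\,b\,\xi(b)\,\Big(\frac{\sigma_0^2}{r_0}-\sum\frac{\sigma_i^2}{r_i}\Big).
$$
By the Cauchy-Schwarz inequality $S\le0$. Equality would make the $\sigma_i$ proportional to the $r_i$, and then $\sqrt{t_0}=\sum\sqrt{t_i}$, which is excluded.~$\rhd$

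\end{document}
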